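# The Shearer–Kleitman conjecture holds in all large dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1979 Shearer and Kleitman conjectured that the lattice of subsets of an $n$-set has $\lfloor n/2\rfloor+1$ pairwise orthogonal decompositions into the minimum number of chains. The best previous result gave four. We prove the conjecture for all sufficiently large $n$.

## 1. Introduction

Let $B_n$ be the lattice of subsets of $[n]$. A *chain decomposition* is a partition of $B_n$ into $\binom n{\lfloor n/2\rfloor}$ chains, the minimum possible number. Two decompositions are *orthogonal* if every chain of one shares at most one set with every chain of the other.

There are at most $\lfloor n/2\rfloor+1$ pairwise orthogonal decompositions. Indeed, every chain in a decomposition contains a set of size $\lceil n/2\rceil$, and a set of size $\lceil n/2\rceil-1$ has only $\lfloor n/2\rfloor+1$ supersets of that size. Shearer and Kleitman [12] conjectured that this bound is attained for every $n$. The following was known.

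- Shearer and Kleitman [12] constructed two orthogonal decompositions for $n\ge2$.
- Spink [13] constructed three for $n\ge24$.
- Däubel, Jäger, Mütze and Scheucher [4] constructed four for $n\ge60$, and verified the conjecture by computer for $n\le7$.

To our knowledge, no larger number has been obtained. We reach the upper bound.

**Theorem 1.** *There is $n_0$ such that, for every $n\ge n_0$, the lattice $B_n$ has $\lfloor n/2\rfloor+1$ pairwise orthogonal chain decompositions. The chains can be chosen to skip no rank.*

Our $n_0$ is very large, and the proof does not cover the finitely many dimensions $8\le n<n_0$. Our chains need not be symmetric, so we do not address the related conjecture of [8] on edge-disjoint symmetric chain decompositions.

### Method

Loeb, Damiani and D'Antona [10] built chains of set partitions by working first with *types*. They indexed the type classes by an auxiliary Boolean lattice and lifted links of that lattice to injections between classes.

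Our proof has a similar scheme for colours, with one colour for each desired decomposition. Colours are sorted into classes, called palettes, indexed by a small Boolean lattice. Its links are lifted to partial injections between palettes. We use these injections to solve the problem exactly at the level of types, in such a way that every lift to a proper colouring works. Where [10] uses an explicit bracketing rule, we use random choices followed by an exact correction.

The result is a colouring theorem. Let $G_a$ be the inclusion graph between
$$X=\binom{[2a-1]}{a-1}\qquad\text{and}\qquad Y=\binom{[2a-1]}{a}.$$
It is bipartite and $a$-regular. We write $N(v)$ for the neighbourhood of $v$ in $G_a$. An *entry at* $x\in X$ is a pair $(xy,c)$ with $y\in N(x)$ and $c\in[a]$. An edge colouring *uses* this entry if it gives $xy$ colour $c$.

**Theorem 2.** *Let $a$ be sufficiently large. Suppose we are given:*

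1. *a set of unordered pairs of entries, called conflicts, each of the form $\{(xy,c),(xy',c')\}$ with $x\in X$ and $y\ne y'$, such that each entry lies in at most $a^{1/5}$ conflicts;*
2. *a family of sets of entries, called tests, each of size at most $a^{30}$, such that for each $x\in X$ at most $a^{30}$ tests contain an entry at $x$.*

*Then $G_a$ has a proper edge colouring with colours $[a]$ that never uses both entries of a conflict, and uses at most $a^{1/10}+a^{-1/2}|T|$ entries of each test $T$.*

Section 2 deduces Theorem 1, and Sections 3–7 prove Theorem 2. Throughout, $n$ and $a$ are sufficiently large and all implicit constants are absolute.

## 2. Theorem 2 implies Theorem 1

Put $M=\lfloor n/2\rfloor+1$. Level $k$ of $B_n$ consists of the $k$-sets. We work downwards from level $n$.

At stage $k$ we have, for each colour $c\in[M]$ and each two consecutive levels among $k,\dots,n$, a matching of inclusion pairs that covers the smaller of the two levels. The matchings of colour $c$ partition levels $k,\dots,n$ into chains that skip no rank.

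For $|y|=k$, let $C_c(y)$ be the stage-$k$ chain of colour $c$ with least element $y$. For $\emptyset\ne Q\subseteq y$, put
$$\nu_k(y,c,Q)=\#\{(y',c'):\ |y'|=k,\ y\setminus y'=Q,\ C_c(y)\cap C_{c'}(y')\ne\emptyset\}.$$
We maintain two properties.

- **(I1)** Chains of different colours share at most one set.
- **(I2)** $\nu_k(y,c,Q)\le n^{|Q|/6}$ for all $y,c,Q$.

Both are trivial at stage $n$. At stage $0$, the number of chains of each colour is
$$\sum_{k=0}^n\binom nk-\sum_{k=1}^n\min\left\{\binom n{k-1},\binom nk\right\}=\binom n{\lfloor n/2\rfloor},$$
so (I1) gives Theorem 1. It remains to pass from stage $k$ to stage $k-1$.

Property (I2) is automatic for $|Q|\ge12$. A chain has at most $n+1$ elements, each on at most $n/2$ chains of other colours, so $\nu_k\le n^2$.

**Embedding.** Let $a=\max(k,n-k+1)$, so that $M\le a\le n$. Choose $F\subseteq[2a-1]\setminus[n]$ of size $a-k$. The map $z\mapsto z\cup F$ embeds level $k-1$ in $X$ and level $k$ in $Y$. A vertex of the smaller level has all its $a$ neighbours in the image. Hence each colour class of a proper $a$-edge-colouring of $G_a$ restricts to a matching covering the smaller level.

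Below, $x,x'$ lie in level $k-1$, the sets $y,y'$ lie in level $k$, and $c,c'\in[M]$.

**Conflicts.** Let $(xy,c)$ conflict with $(xy',c')$ if $y\ne y'$ and $C_c(y)\cap C_{c'}(y')\ne\emptyset$. Here $y\setminus y'=y\setminus x$. By (I2), each entry lies in at most $n^{1/6}\le a^{1/5}$ conflicts.

**Tests.** For $x\subset y$, a colour $c$, and $Q\subseteq x$ with $1\le j=|Q|\le11$, define
$$T(x,y,c,Q)=\{(x'y',c'):\ x'\subset y',\ y'\ne y,\ x\setminus x'=Q,\ C_c(y)\cap C_{c'}(y')\ne\emptyset\}.$$
For an entry of this test, $y\setminus y'$ is a nonempty subset of $Q\cup(y\setminus x)$. By (I2), there are at most $2^{j+1}n^{(j+1)/6}$ choices of $(y',c')$. The single element of $y'\setminus x'$ lies in $Q\cup(y'\setminus x)$, a set of size at most $2j+1$. Thus
$$|T(x,y,c,Q)|=O(n^{(j+1)/6}).$$
A given $x'$ occurs only in tests with $|x\setminus x'|\le11$ and $Q=x\setminus x'$. There are $O(n^{24})$ of these.

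So Theorem 2 applies. We take the colour classes $1,\dots,M$ as the new matchings.

**Proof of (I1).** Suppose two chains of different colours now share two sets. One of these is a set $x$ of level $k-1$, since (I1) held before. The chains reach $x$ along edges $xy$ and $xy'$ of different colours, so $y\ne y'$. They also meet above $x$. The colouring therefore uses both entries of a conflict, a contradiction.

**Proof of (I2).** Fix $x,c,Q$ with $1\le j=|Q|\le11$. If $C_c(x)=\{x\}$, then $\nu_{k-1}(x,c,Q)=0$. Otherwise let $xy$ be the new edge of colour $c$ at $x$.

A pair $(x',c')$ counted by $\nu_{k-1}(x,c,Q)$ has $x'\ne x$. So there is a new edge $x'y'$ of colour $c'$ with $C_c(y)\cap C_{c'}(y')\ne\emptyset$. If $y'=y$, then $x'=y\setminus Q$, which accounts for at most one pair. The other pairs give distinct used entries of $T(x,y,c,Q)$. Hence
$$\nu_{k-1}(x,c,Q)\le1+n^{1/10}+O(n^{j/6-1/3})\le n^{j/6}.\qquad\square$$

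## 3. Tools

We use the following standard facts.

**Concentration.** A sum of independent indicators with mean $\mu$ is at most $\mu/2$ with probability at most $e^{-\mu/8}$ (Chernoff). If $Z$ is a sum of independent mean-zero variables, each bounded by $K$ in absolute value, and $\operatorname{Var}Z\le V$, then (Bernstein)
$$\Pr(|Z|\ge\lambda)\le2\exp\left(-\frac{\lambda^2}{2V+2K\lambda/3}\right).$$

**König's theorem.** A $d$-regular bipartite graph has a proper $d$-edge-colouring.

**Flows.** A *flow* on a graph is an antisymmetric real function $f$ on ordered pairs of adjacent vertices. Put $\operatorname{div}f(v)=\sum_w f(v,w)$. Give the edges nonnegative capacities, and let $\beta$ be a function on the vertices with sum zero. Suppose that, for every vertex set $U$, the sum of $\beta$ over $U$ is at most the total capacity of the edges leaving $U$. Gale's theorem [7] gives a flow with divergence $\beta$ whose absolute value on each edge is at most the capacity.

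**Integral orientations.** Suppose each edge of a graph divides a unit of mass between its ends, and each vertex receives an integer total. Then some orientation has these totals as its in-degrees. This follows from the integrality theorem for network flows.

**The Johnson graph.** Let $J$ be the graph on $Y$ in which $y,y'$ are adjacent when $y\cap y'\in X$. It is connected, and its least positive Laplacian eigenvalue is $2a-1$ [2, §9.1]. Consequently, at least $a|U|/2$ edges leave any $U\subseteq Y$ with $|U|\le|Y|/2$.

We also need the local lemma [5], in its lopsided form [6] and with the conditional estimate used in [9]. For a family $\mathcal S$ of events, let $\overline{\mathcal S}$ be the event that none of them occurs. Given a finite family $\mathcal A$, call $\mathcal N\subseteq\mathcal A$ a *neighbourhood* of an event $B$ if
$$\Pr(B\cap\overline{\mathcal S})\le\Pr(B)\Pr(\overline{\mathcal S})\qquad\text{for all }\mathcal S\subseteq\mathcal A\setminus\mathcal N.$$

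**Lemma 3.** *Suppose each event of $\mathcal A$ has probability at most $p$ and a neighbourhood of size at most $d$, where $d\ge1$ and $4pd\le1$. Then $\Pr(\overline{\mathcal A})>0$. Moreover, any event $B$ with neighbourhood $\mathcal N$ satisfies*
$$\Pr(B\mid\overline{\mathcal A})\le\Pr(B)(1-2p)^{-|\mathcal N|}.$$

*Proof.* We show by induction on $|\mathcal S|$ that $\Pr(\overline{\mathcal S})>0$ and $\Pr(A\mid\overline{\mathcal S})\le2p$ for all $A\in\mathcal A$ and $\mathcal S\subseteq\mathcal A$. The chain rule and the inductive hypothesis give positivity, and also
$$\Pr(B\mid\overline{\mathcal S})\le\frac{\Pr(B\mid\overline{\mathcal S\setminus\mathcal N})}{\Pr(\overline{\mathcal S\cap\mathcal N}\mid\overline{\mathcal S\setminus\mathcal N})}\le\Pr(B)(1-2p)^{-|\mathcal N|}.$$
For $B=A$ this is at most $p/(1-2pd)\le2p$. Taking $\mathcal S=\mathcal A$ gives the last assertion. $\square$

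## 4. Palettes and switches

Fix conflicts and tests as in Theorem 2. Put
$$s=\lceil\log_2a^{4/5}\rceil,\qquad L=2^s,\qquad D=a/L,\qquad r=\lfloor D/s\rfloor,\qquad\eta=a^{-1/3}.$$
Then $a^{1/5}/2<D\le a^{1/5}$, $r\ge a^{0.19}$ and $D/r\le2s$.

### 4.1 The auxiliary Boolean lattice

Call the elements of $B_s$ *types*, and its cover relations *links*. A link $\ell$ has lower end $\ell^-$ and upper end $\ell^+$. There are at most $a$ links.

Partition $[a]$ into *palettes* $P_i$, for $i\in B_s$, of sizes $\lfloor D\rfloor$ or $\lceil D\rceil$. For each link $\ell$ choose $r$ pairs in $P_{\ell^-}\times P_{\ell^+}$, called the *$\ell$-pairs*, so that no colour is in two pairs overall. This is possible because $rs\le\lfloor D\rfloor$.

For $\sigma\in[a]$, let $\Lambda(\sigma)$ be the union of the palette of $\sigma$ and the palette of its partner, if it has one. Then $|\Lambda(\sigma)|\le3D$, and each colour lies in $\Lambda(\sigma)$ for at most $3D$ values of $\sigma$.

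A *current* is a real function $\varphi$ on the links. Its boundary is
$$\partial\varphi=\sum_\ell\varphi(\ell)(\mathbf 1_{\ell^+}-\mathbf 1_{\ell^-})\in\mathbb R^{B_s},$$
and it is a *circulation* if $\partial\varphi=0$.

Order the types linearly. If $i$ precedes $j$, let $\varphi^{ij}$ be the unit current along the path from $i$ to $j$ that changes the differing coordinates in increasing order. Put $\varphi^{ji}=-\varphi^{ij}$ and $\varphi^{ii}=0$. These paths have length at most $s$. Among the increasing-order paths for all $L^2$ ordered pairs, exactly $L$ use a given link. Therefore
$$\partial\varphi^{ij}=\mathbf 1_j-\mathbf 1_i,\qquad\varphi^{ji}=-\varphi^{ij},\qquad\sum_{i,j}|\varphi^{ij}(\ell)|\le2L.\tag{1}$$

### 4.2 A random bijection at one vertex

Fix $x\in X$. A *cell* is a pair $(y,\sigma)\in N(x)\times[a]$, with row $y$ and column $\sigma$. Two cells $(y,\sigma)$ and $(y',\sigma')$ in different rows and different columns *clash* if $(xy,c)$ conflicts with $(xy',c')$ for some $c\in\Lambda(\sigma)$ and $c'\in\Lambda(\sigma')$. Each cell clashes with at most $\Delta=9a^{3/5}$ others.

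Regard a bijection $\pi:N(x)\to[a]$ as a set of cells. Call it *safe* if no two of its cells clash.

**Lemma 4.** *Safe bijections exist, and a uniformly random safe bijection contains:*

*(a) any $j$ given cells with probability at most $(3/a)^j$;*

*(b) any two given cells with probability at most $(1+\eta)/a^2$;*

*(c) any given cell with probability between $(1-\eta)/a$ and $(1+\eta)/a$.*

*Proof.* Start with a uniformly random bijection. Each clashing pair defines a bad event, of probability $1/(a(a-1))$.

Let $B$ be a set of $j$ cells in distinct rows and columns. The bad events sharing a row or column with $B$ form a neighbourhood of the event $B\subseteq\pi$ (see [6, 11]). To see this, let $B'$ be any other injective assignment of the same rows. Choose a column permutation that takes $B$ to $B'$ and fixes all columns used by neither. It maps bijections containing $B$ injectively to bijections containing $B'$, and it creates new cells only in rows or columns of $B$. So it preserves avoidance of any family of the other bad events. Averaging over $B'$ proves the assertion.

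This neighbourhood has size at most $2ja\Delta$. By Lemma 3, safe bijections exist, and
$$\Pr(B\subseteq\pi\mid\pi\text{ safe})\le(1+O(\Delta/a))^j\,\frac{(a-j)!}{a!}.$$
Since $(a-j)!/a!\le(e/a)^j$ and $\Delta/a=o(\eta)$, all the upper bounds follow.

For the lower bound in (c), fix $(y,\sigma)$ and let $\pi$ be a uniformly random safe bijection. Put $y'=\pi^{-1}(\sigma)$ and $\sigma'=\pi(y)$. Obtain $\pi^*$ by exchanging the values at $y$ and $y'$. If $\pi^*$ is unsafe, then one of the following holds.

- The cell $(y,\sigma)$ clashes with a cell of $\pi$. This has probability at most $\Delta(3/a)$.
- The cell $(y,\sigma)$ clashes with $(y',\sigma')$. This has probability at most $\Delta(3/a)^2$.
- We have $y'\ne y$, and $(y',\sigma')$ clashes with a cell of $\pi$. Summing over $y'$, $\sigma'$ and that cell bounds the probability by $a^2\Delta(3/a)^3$.

So $\pi^*$ is safe with probability $1-O(\Delta/a)$. It contains $(y,\sigma)$, and the map $\pi\mapsto\pi^*$ is at most $a$-to-one. The lower bound follows. $\square$

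Let $\pi_x$ be a uniformly random safe bijection. The preimage $\{y,y'\}$ of an $\ell$-pair is an *$\ell$-switch at $x$*. There are exactly $r$ of these for each $\ell$, and all switches at $x$ are disjoint.

Let $q_\ell(y,y')$ be the probability that $\{y,y'\}$ is an $\ell$-switch at $x$. Lemma 4 gives
$$q_\ell(y,y')\le\frac{2r(1+\eta)}{a^2},\qquad\frac{2r(1-\eta)}a\le\sum_{y'}q_\ell(y,y')\le\frac{2r(1+\eta)}a.\tag{2}$$
For $U\subseteq N(x)$, apply (2) to the smaller of $U$ and $N(x)\setminus U$. This gives
$$\sum_{y\in U,\ y'\in N(x)\setminus U}q_\ell(y,y')\ge\frac r{2a}\min(|U|,a-|U|).\tag{3}$$

### 4.3 Exact marginals

*Orienting* a switch means choosing one of its two elements as its head. An orientation of all switches at $x$ gives each edge $xy$ a type $g(xy)$, as follows.

- If $y$ lies in an $\ell$-switch at $x$, then $g(xy)=\ell^+$ when $y$ is the head, and $g(xy)=\ell^-$ otherwise.
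- If $y$ lies in no switch at $x$, then $g(xy)$ is the index of the palette containing $\pi_x(y)$.

For every orientation,
$$P_{g(xy)}\subseteq\Lambda(\pi_x(y)),\quad\text{and exactly }|P_i|\text{ edges at }x\text{ have type }i.\tag{4}$$

**Lemma 5.** *The switches at $x$ can be oriented randomly so that, conditional on $\pi_x$, each element of each switch is its head with probability in $[1/4,3/4]$, and, unconditionally,*
$$\Pr(g(xy)=i)=|P_i|/a\qquad\text{for all }y\in N(x),\ i\in B_s.\tag{5}$$

*Proof.* First orient by fair coins, and put $Z_y(i)=|P_i|/a-\Pr(g(xy)=i)$. If $\pi_x(y)$ were exactly uniform, $Z_y$ would vanish. Lemma 4(c) therefore gives $|Z_y(i)|\le\eta|P_i|/a\le2\eta D/a$. Also $\sum_iZ_y(i)=0$, and $\sum_yZ_y(i)=0$ by (4).

Define the current $\beta_y=L^{-1}\sum_{i,j}Z_y(j)\varphi^{ij}$. By (1),
$$\partial\beta_y=Z_y,\qquad|\beta_y(\ell)|\le4\eta D/a,\qquad\sum_y\beta_y=0.$$

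Fix $\ell$. Since $32\eta D\le r$, inequality (3) and Gale's theorem give a flow $f_\ell$ on the complete graph on $N(x)$ with $|f_\ell|\le q_\ell/4$ and $\operatorname{div}f_\ell(y)=\beta_y(\ell)$.

Whenever $\{y,y'\}$ is an $\ell$-switch, now make $y$ its head with probability
$$\frac12+\frac{f_\ell(y,y')}{q_\ell(y,y')}.$$
This changes $\mathbb E\,\mathbf 1_{g(xy)}$ by
$$\sum_\ell\sum_{y'}f_\ell(y,y')(\mathbf 1_{\ell^+}-\mathbf 1_{\ell^-})=\partial\beta_y=Z_y,$$
which proves (5). $\square$

## 5. The errors at the vertices of Y

Make these random choices independently for all $x\in X$. By (4), every vertex of $X$ has $|P_i|$ edges of type $i$. We will achieve the same at $Y$ by reorienting switches. This section determines the in-degrees that are needed.

Fix any proper $a$-edge-colouring of $G_a$, and let $g_0(e)$ be the index of the palette containing the colour of $e$. Put $\varphi_e=\varphi^{g(e),g_0(e)}$. For every vertex $v\in X\cup Y$, equations (1) and (5) give
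$$\sum_{e\ni v}\mathbb E\varphi_e=\sum_{i,j}\frac{|P_i||P_j|}a\varphi^{ij}=0,\qquad\sum_{e\ni v}\mathbb E|\varphi_e(\ell)|\le\frac{4D^2}a\cdot2L=8D.\tag{6}$$

For $x\in X$, the current $\kappa_x=\sum_{e\ni x}\varphi_e$ is an integer circulation by (4), and $\sum_\ell|\kappa_x(\ell)|\le as$. So it is a sum of at most $as$ unit currents around cycles, with no cancellation on any link.

By a fixed rule, choose such cycles and divide them into $a$ bundles, possibly empty, of at most $s$ cycles each. Assign the bundles to the edges at $x$ by a uniformly random bijection. Let $\kappa_{xy}$ be the sum of the bundle assigned to $xy$. By (6),
$$\mathbb E\kappa_{xy}=\mathbb E\kappa_x/a=0,\qquad\mathbb E|\kappa_{xy}(\ell)|=\mathbb E|\kappa_x(\ell)|/a\le8D/a.$$

The integer currents $\psi_{xy}=\varphi_{xy}-\kappa_{xy}$ therefore satisfy
$$\partial\psi_{xy}=\mathbf 1_{g_0(xy)}-\mathbf 1_{g(xy)},\qquad\sum_{y\in N(x)}\psi_{xy}=0,\qquad|\psi_{xy}(\ell)|\le s+1,\tag{7}$$
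and, for each $y\in Y$,
$$\sum_{x\in N(y)}\mathbb E\psi_{xy}=0,\qquad\sum_{x\in N(y)}\mathbb E|\psi_{xy}(\ell)|\le16D.\tag{8}$$

Let $\omega_x$ denote all the choices made at $x$: the bijection $\pi_x$, the orientations, and the assignment of bundles. The variables $\omega_x$ are independent.

Now fix a link $\ell$, which we mostly suppress from the notation. Let $H=H_\ell$ be the graph on $Y$ whose edges are all the $\ell$-switches. It is a subgraph of $J$ with maximum degree at most $a$. An edge $\{y,y'\}$ can arise only at $x=y\cap y'$.

Let $h_{xy}$ be the indicator that $y$ is the head of an $\ell$-switch at $x$, and put $\bar h_{xy}=\mathbb E(h_{xy}\mid\pi_x)$. Define
$$\zeta_{xy}=h_{xy}-\bar h_{xy}+\psi_{xy}(\ell)-\mathbb E\psi_{xy}(\ell).$$
This depends only on $\omega_x$. By (2), (7) and (8),
$$\mathbb E\zeta_{xy}=0,\qquad|\zeta_{xy}|\le2s+3,\qquad\sum_{y\in N(x)}\zeta_{xy}=0,\qquad\sum_{x\in N(y)}\mathbb E|\zeta_{xy}|\le40D.\tag{9}$$
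Put $\zeta(y)=\sum_{x\in N(y)}\zeta_{xy}$.

**Lemma 6.** *Suppose that, for every link $\ell$, the graph $H_\ell$ carries a flow $f$ with $|f|\le1/4$ and $\operatorname{div}f=\zeta$. Then the switches can be reoriented so that every vertex of $G_a$ has exactly $|P_i|$ edges of type $i$, for every $i$.*

*Proof.* Fix $\ell$. Let each $\ell$-switch $\{y,y'\}$ at $x$ give mass $\bar h_{xy}+f(y,y')$ to $y$, and symmetrically to $y'$. By Lemma 5, these two masses are nonnegative and sum to one. By (8), the total received by $y$ is
$$\sum_x\bar h_{xy}+\zeta(y)=\sum_xh_{xy}+\sum_x\psi_{xy}(\ell),$$
which is an integer. So $H_\ell$ can be reoriented to change the in-degree of each $y$ by exactly $\sum_x\psi_{xy}(\ell)$.

Do this for every link. By (7), the vector $\sum_x\mathbf 1_{g(xy)}$ of type counts at $y$ changes by
$$\sum_x\partial\psi_{xy}=\sum_x\bigl(\mathbf 1_{g_0(xy)}-\mathbf 1_{g(xy)}\bigr).$$
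It becomes $\sum_x\mathbf 1_{g_0(xy)}=(|P_i|)_i$. The counts at $X$ remain correct by (4). $\square$

## 6. A good outcome exists

We will build the flows in two steps. A bounded number of rounds of diffusion, as in load balancing [3], makes the errors very small. Weak expansion of $H$ then carries what remains.

To make the errors independent of the edges along which they diffuse, we split $X$ in two. Fix a partition $X=X_0\cup X_1$ such that each $y\in Y$ has at least $a/4$ neighbours in each part. It exists by Lemma 3: under a random partition each $y$ fails with probability at most $2e^{-a/16}$, and this event has a neighbourhood of size at most $a^2$.

For a fixed link and $b\in\{0,1\}$, let $H^b\subseteq H$ consist of the switches at vertices of $X_b$. Write $d_b$ for its degree function, and put
$$\zeta^b(y)=\sum_{x\in N(y)\cap X_b}\zeta_{xy}.$$
Call $y$ *$b$-normal* if both of the following hold.

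- $d_b(y)\ge r/8$.
- Each element of $[2a-1]$ lies in $y\triangle y'$ for at most $a^{0.1}$ neighbours $y'$ of $y$ in $H^b$.

Put $\tau=1000$. Call $v$ *$b$-interior* if all vertices within distance $\tau$ of $v$ in $H^b$ are $b$-normal. Let $W_b^t(v,w)$ be the $t$-step transition probability of simple random walk on $H^b$.

**Lemma 7.** *If $v$ is $b$-interior, then $W_b^\tau(v,w)\le a^{-40}$ for every $w$. In particular, a component of $H^b$ consisting of $b$-normal vertices has at least $a^{40}$ vertices.*

*Proof.* We may assume $|v\triangle w|\le2\tau$. Each step of the walk toggles two elements of $[2a-1]$. Call a step *old* if it toggles an element of $v\triangle w$ or an element toggled earlier. There are at most $4\tau$ such elements. So, conditional on the past, a step is old with probability at most
$$\theta=32\tau a^{0.1}/r=O(a^{-0.09}).$$

Suppose the walk ends at $w$. The steps that are not old toggle disjoint pairs of elements. Each of these elements must be toggled again, necessarily in an old step. Thus at least $\tau/2$ steps are old. This has probability at most $2^\tau\theta^{\tau/2}=O(a^{-45})$. $\square$

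For a $b$-interior vertex $v$ and $0\le t\le\tau$, define
$$u_t^b(v)=\sum_wW_b^t(v,w)\,\frac{\zeta^{1-b}(w)}{d_b(w)},\tag{10}$$
where the sum is over the vertices $w$ that the walk can reach.

**Proposition 8.** *Some outcome of the variables $\omega_x$ has all the following properties.*

*(A) For each test $T$, at most $a^{0.1}+a^{-1/2}|T|$ edges $xy$ satisfy $(xy,c)\in T$ for some $c\in\Lambda(\pi_x(y))$.*

*(B) For each link and each $b$, every vertex of $Y$ is $b$-normal.*

*(C) For each link, each $b$ and each $v$, we have $|u_t^b(v)|\le a^{-0.04}$ for $t<\tau$, and $|u_\tau^b(v)|\le a^{-19}$.*

*(D) For each link and each $U\subseteq Y$ with $|U|\le|Y|/2$, at least $a^{-10}|U|$ edges of $H$ leave $U$.*

*Proof.* Put $p=\exp(-a^{0.1})$. We first express (A)–(C) as the avoidance of events of probability at most $p$.

**Events for (A).** Let $T^*$ be the set of pairs $(xy,\sigma)$ such that $(xy,c)\in T$ for some $c\in\Lambda(\sigma)$. Then $|T^*|\le3D|T|$. Let $j$ be the least integer exceeding $a^{0.1}+a^{-1/2}|T|$. If (A) fails for $T$, then $\pi_x(y)=\sigma$ for $j$ members $(xy,\sigma)$ of $T^*$. By Lemma 4(a) and independence, this has probability at most
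$$\binom{|T^*|}j\left(\frac3a\right)^j\le\left(\frac{9eD|T|}{aj}\right)^j\le(9ea^{-0.3})^j\le p.$$

**Events for (B).** The degree $d_b(y)$ is a sum of independent indicators, with mean at least $r/4$ by (2). It is less than $r/8$ with probability at most $e^{-r/32}$.

An element $z\in y$ lies in $y\triangle y'$ for at most one neighbour $y'$, because that switch must be at $x=y\setminus\{z\}$. For $z\notin y$, the number of such neighbours is a sum of independent indicators, with mean at most $4r/a\le1$ by (2). It is at least $j$ with probability at most $1/j!$. Hence $y$ fails to be $b$-normal with probability at most
$$e^{-r/32}+\frac a{\lceil a^{0.1}\rceil!}\le p.$$

**Events for (C).** Put $\mu_t=1$ for $t<\tau$, and $\mu_\tau=a^{-39}$. For each link and each $b,v,t$, consider the event
$$v\text{ is }b\text{-interior}\quad\text{and}\quad|u_t^b(v)|>\sqrt{\mu_t}\,a^{-0.04}.$$

Condition on all $\omega_x$ with $x\in X_b$. This fixes $H^b$, and we may assume that $v$ is $b$-interior. Then
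$$u_t^b(v)=\sum_{x\in X_{1-b}}Z_x,\qquad Z_x=\sum_{w\in N(x)}W_b^t(v,w)\frac{\zeta_{xw}}{d_b(w)}.$$
The $Z_x$ are independent and have mean zero. We have $\sum_{w\in N(x)}W_b^t(v,w)\le\mu_t$, using Lemma 7 when $t=\tau$. So (9) gives
$$|Z_x|\le\frac{8(2s+3)\mu_t}r,\qquad\sum_x\mathbb E|Z_x|\le\frac{320D}r=O(s).$$
The total variance is at most the product of these two bounds, which is $O(\mu_ts^2/r)$. By Bernstein's inequality, the event has probability at most
$$2\exp\bigl(-\Omega(a^{-0.08}r/s^2)\bigr)\le p.$$

**Applying the local lemma.** Let $\mathcal A$ be the family of all these events. An event for (B) or (C) at $v$ depends only on the $\omega_x$ with $x$ adjacent to a vertex within $J$-distance $\tau$ of $v$. Together with the hypotheses on tests, this shows that each event depends on $a^{O(1)}$ variables and each variable affects $a^{O(1)}$ events. Lemma 3 gives $\Pr(\overline{\mathcal A})>0$. Properties (A)–(C) hold on $\overline{\mathcal A}$.

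**Property (D).** We use the two-round counting idea of Ajtai, Komlós and Szemerédi [1]. Put $\varepsilon=a^{-10}$ and fix a link. For $U\subseteq Y$ with $1\le m=|U|\le|Y|/2$, let $E_U^b$ be the event that every vertex of $U$ is $b$-normal and at most $\varepsilon m$ edges of $H^b$ leave $U$. The events $E_U^0$ and $E_U^1$ are independent. On $\overline{\mathcal A}$, a failure of (D) at $U$ implies both.

*Claim 1. For each $b$ and in every outcome, $E_U^b$ holds for at most $e^{6a\varepsilon m}$ sets $U$ of size $m$. It holds for none if $m<a^{10}$.*

Suppose $E_U^b$ holds, and let $F$ be the set of edges of $H^b$ leaving $U$. Then $U$ is a union of components of $H^b-F$. At most $\lfloor\varepsilon m\rfloor$ of these components meet an edge of $F$. Each of the others has at least $a^{40}$ vertices by Lemma 7, so there are at most $\lfloor\varepsilon m\rfloor$ of those too. In particular, $\varepsilon m\ge1$.

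The set $U$ is determined by the ends of the edges of $F$, listed in pairs, and one vertex from each of its components. This leaves at most $(|Y|+1)^{4\varepsilon m}\le4^{4a\varepsilon m}\le e^{6a\varepsilon m}$ possibilities, proving the claim.

*Claim 2. For each $U$ there is $b$ with $\Pr(E_U^b)\le e^{-m/(16a^2)}$.*

At least $am/2$ edges of $J$ leave $U$, and each $N(x)$ contains at most $a^2/4$ of them. So at least $2m/a$ vertices $x$ have neighbours both inside and outside $U$. At least $m/a$ of these lie in one part $X_b$.

At each such $x$, the expected number of $\ell$-switches leaving $U$ is at least $r/(2a)$, by (3). There are only $r$ $\ell$-switches at $x$, so at least one leaves $U$ with probability at least $1/(2a)$. These events are independent, and the expected number that occur is at least $m/(2a^2)\ge2\varepsilon m$. Chernoff's bound proves the claim.

By independence and the two claims,
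$$\sum_{|U|=m}\Pr(E_U^0\cap E_U^1)\le e^{-m/(16a^2)}\sum_{|U|=m}\bigl(\Pr(E_U^0)+\Pr(E_U^1)\bigr)\le2e^{6a\varepsilon m-m/(16a^2)},$$
and the sum vanishes for $m<a^{10}$.

The event $E_U^0\cap E_U^1$ depends on at most $am$ variables, so it has a neighbourhood in $\mathcal A$ of size at most $a^{O(1)}m$. By Lemma 3, conditioning on $\overline{\mathcal A}$ multiplies its probability by at most $\exp(pa^{O(1)}m)\le e^{m/a^3}$. Summing over links and sizes gives
$$\Pr(\text{(D) fails}\mid\overline{\mathcal A})\le2a\sum_{m\ge a^{10}}e^{-m/(32a^2)}<1.\qquad\square$$

## 7. Proof of Theorem 2

Take an outcome given by Proposition 8, and fix a link. By (B), every vertex is $b$-interior for both values of $b$. Define a flow on $H^b$ by
$$f_b(v,w)=\sum_{t=0}^{\tau-1}\bigl(u_t^b(v)-u_t^b(w)\bigr).$$
By (C), $|f_b|\le2\tau a^{-0.04}\le1/8$. By (10), $u_{t+1}^b(v)$ is the average of $u_t^b$ over the neighbours of $v$ in $H^b$. Hence
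$$\operatorname{div}f_b(v)=d_b(v)\sum_{t=0}^{\tau-1}\bigl(u_t^b(v)-u_{t+1}^b(v)\bigr)=\zeta^{1-b}(v)-d_b(v)u_\tau^b(v).$$

The graphs $H^0$ and $H^1$ are edge-disjoint. So $f_0+f_1$ is a flow on $H$, bounded by $1/8$, with divergence $\zeta-\rho$, where
$$\rho(v)=d_0(v)u_\tau^0(v)+d_1(v)u_\tau^1(v).$$

By (C), $|\rho|\le a^{-18}$. Also $\sum_v\rho(v)=0$, because $\zeta$ sums to zero by (9), as does every divergence. Thus, for every $U\subseteq Y$,
$$\sum_{v\in U}\rho(v)\le a^{-18}\min(|U|,|Y\setminus U|).$$
By (D) and Gale's theorem, $H$ carries a flow $f_2$ with $|f_2|\le1/8$ and divergence $\rho$. The flow $f_0+f_1+f_2$ is bounded by $1/4$ and has divergence $\zeta$.

This holds for every link, so Lemma 6 applies. After reorientation, the edges of type $i$ form a $|P_i|$-regular spanning subgraph of $G_a$. By König's theorem, colour this subgraph properly with the palette $P_i$. Together these colourings form a proper $a$-edge-colouring of $G_a$.

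Reorientation did not change the bijections $\pi_x$. By (4), each edge $xy$ has received a colour in $\Lambda(\pi_x(y))$. Since every $\pi_x$ is safe, the colouring never uses both entries of a conflict. By (A), it uses at most $a^{1/10}+a^{-1/2}|T|$ entries of each test $T$. This proves Theorem 2, and with it Theorem 1. $\square$
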